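# Quantum Gibbs states are globally Markov at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be the Gibbs state of a finite-range quantum spin Hamiltonian, in any dimension and at any inverse temperature $\beta$. For every partition of the lattice into regions $A,B,C$ we prove
$$I(A:C|B)_\rho\le c_\beta\,\min\{|\partial A|,|\partial C|\}\,e^{-d(A,C)/\xi},\qquad \xi=O(1+\beta).$$
This settles the global Markov conjecture for finite-range interactions. In dimension two and higher, previous bounds valid at all temperatures had a prefactor exponential in the size of a region or of its boundary. The proof combines a time-localised Heisenberg evolution, reminiscent of the localised Davies construction of Galkowski and Zworski, with an entropy inequality obtained from matrix outer factorisation.

## 1. Introduction

### 1.1 The problem and previous results

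For a state $\rho$ on a system $\Lambda=A\sqcup B\sqcup C$, the conditional mutual information is
$$I(A:C|B)_\rho=S(\rho_{AB})+S(\rho_{BC})-S(\rho_B)-S(\rho),$$
where $S$ is the von Neumann entropy. It vanishes for Gibbs states of classical or commuting Hamiltonians whenever $B$ shields $A$ from $C$ [2].

For noncommuting Hamiltonians it is conjectured to decay rapidly in $r=d(A,C)$ at every temperature. The strongest form of this conjecture, the *global Markov property*, requires a prefactor at most polynomial in the sizes of the regions. Chen and Rouzé [3, §I.A] state it as an open problem; see also [4].

The best known bounds are listed below, up to $\beta$-dependent constants.

| Reference | Regime | Bound on $I(A:C\mid B)$ |
|---|---|---|
| Kato–Brandão [5]; Kuwahara [4] | one dimension | $e^{-c\sqrt r}$; $e^{-cr}$ |
| Kato–Kuwahara [6] | assuming rapid mixing or uniform clustering | $\mathrm{poly}(\lvert\Lambda\rvert)$ times a stretched exponential |
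| Bakshi–Liu–Moitra–Tang [7] | high temperature | $\lvert A\rvert\lvert C\rvert e^{-cr}$ |
| Kim–Yang–Lee [8] | high temperature | $\min\{\lvert\partial A\rvert,\lvert\partial C\rvert\}e^{-cr}$ |
| Kuwahara [4] | all temperatures | $e^{c'(\lvert A\rvert+\lvert C\rvert)-cr/\log r}$ |
| Chen–Rouzé [3] | all temperatures | $\lvert A\rvert\lvert C\rvert e^{c'\min\{\lvert A\rvert,\lvert C\rvert\}-cr}$ |
| Yang [9] | all temperatures | $e^{c'\min\{\lvert\partial A\rvert,\lvert\partial C\rvert\}-cr}$ |

For a cube $A$ of side $n$ in $\mathbb Z^\nu$, the best all-temperature bound [9] needs a buffer of width of order $n^{\nu-1}$. We show that width of order $\log n$ suffices.

### 1.2 Setting and results

Let $\Lambda$ be a finite set, with a finite-dimensional Hilbert space at each site. Let $\Gamma$ be a family of nonempty subsets of $\Lambda$, and put
$$H=\sum_{\gamma\in\Gamma}h_\gamma,\qquad Z=\operatorname{tr}e^{-\beta H},\qquad \rho=e^{-\beta H}/Z.$$
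Each $h_\gamma$ is Hermitian and supported in $\gamma$, with $\|h_\gamma\|\le1$. We allow $h_\gamma=0$.

Two sites are adjacent if they lie in a common $\gamma$, and $d$ is the resulting graph distance. For $X\subset\Lambda$ write
$$X[k]=\{x:d(x,X)\le k\},\qquad H_X=\sum_{\gamma\subset X}h_\gamma,\qquad \partial X=\{\gamma\in\Gamma:\gamma\text{ meets both }X\text{ and }X^c\}.$$
We assume polynomial growth, with constants $\kappa\ge1$ and $\nu\ge0$:

**(G)** For every $\gamma\in\Gamma$ and every integer $k\ge0$, at most $\kappa(1+k)^\nu$ members of $\Gamma$ meet $\gamma[k]$.

Every bounded finite-range interaction on a subset of $\mathbb Z^\nu$ fits this setting after rescaling. We write $D(\cdot\|\cdot)$ for the relative entropy and $\|\cdot\|_p$ for the unnormalised Schatten norms.

**Theorem 1.** *Assume (G). There are $c_1,c_2>0$, depending only on $\kappa$ and $\nu$, with the following property. Let $\beta>0$, let $\Lambda=A\sqcup B\sqcup C$, and let $r$ be an integer with $1\le r\le d(A,C)$. Then there is a Hermitian $W$ supported in $B$ such that the state $\rho^W\propto e^{-\beta(H_{BC}+W)}$ on $BC$ satisfies*
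$$I(A:C|B)_\rho+D(\rho_{BC}\|\rho^W)\le\varepsilon:=c_1\,\beta(1+\beta)^\nu\,|\partial A|\,\exp\Big(-\frac{c_2\,r}{1+\beta}\Big).\tag{1}$$

Both terms on the left are nonnegative, so the theorem has three consequences.

* **Global Markov property.** We have $I(A:C|B)_\rho\le\varepsilon$. By symmetry, $|\partial A|$ may be replaced here by $\min\{|\partial A|,|\partial C|\}$.
* **Recovery.** By the Fawzi–Renner theorem [10], some channel $\mathcal R:B\to AB$ satisfies $\|\mathcal R(\rho_{BC})-\rho\|_1\le2\sqrt\varepsilon$. An erased region of any size can therefore be restored from a collar of logarithmic width.
* **Effective Hamiltonians.** Take $B=A[r-1]\setminus A$. Up to relative entropy $\varepsilon$, tracing out $A$ changes the Hamiltonian of the remaining system only within distance $r$ of $A$.

The constants do not depend on the local dimensions. The linear dependence on the boundary is optimal, because taking $n$ decoupled copies of a system multiplies both $I(A:C|B)$ and $|\partial A|$ by $n$.

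The hypothesis $A\cup B\cup C=\Lambda$ can be dropped at high temperature [8], but not in general. A counterexample is the low-temperature Ising model with $B$ empty.

We also obtain a bound on arbitrary graphs of bounded degree.

**Theorem 2.** *Assume only that each $\gamma\in\Gamma$ meets at most $\kappa$ members of $\Gamma$. Then (1) holds with $\varepsilon$ replaced by*
$$c_1\beta\,|\Gamma|\,\exp\big(-c_2\sqrt{r/(1+\beta)}\big),$$
*where $c_1,c_2>0$ depend only on $\kappa$.*

### 1.3 The method

Galkowski and Zworski [1], building on Chen, Kastoryano and Gilyén [11], construct pseudolocal operators that are compatible with a Gibbs state. They average the real-time Heisenberg evolution against a holomorphic, super-exponentially decaying weight. Imaginary time enters only through a shift of that weight. Locality comes from an Egorov theorem valid for all times, whose exponentially growing constants are absorbed by the weight.

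Lemma 6 resembles this mechanism, with the Lieb–Robinson bound in place of Egorov's theorem. We use it to replace $e^{izH}$ by a holomorphic product $L(z)R(z)$, where $L$ acts on $AB$ and $R$ acts on $BC$.

At $\operatorname{Im}z=\beta/2$ the factor $L$ may be exponentially large in $|\partial A|$, so estimating the two factors separately would give an exponential prefactor. Proposition 4 avoids this. A holomorphic change of gauge on $B$ normalises $L$ exactly, and after that only the norm of the product $LR$ matters.

## 2. An entropy inequality

Fix $\beta>0$. Call a matrix function $F$ *admissible* if

* $F$ and $F^{-1}$ are holomorphic and bounded on $|\operatorname{Im}z|<\beta/2$;
* $F(t)$ is unitary for real $t$, and $F(0)=1$.

Its *generator* $G_F=-iF'(0)$ is Hermitian. Products and inverses of admissible functions are admissible, and generators add under products. By Fatou's theorem the boundary values $F(t+i\beta/2)$ exist for almost every $t$. Define
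$$\mathcal E(F)=\int_{\mathbb R}p(t)\log\|F(t+i\beta/2)\|_2^2\,dt,\qquad p(t)=\frac{\pi}{2\beta\cosh^2(\pi t/\beta)}.$$
The function $p$ is a probability density.

The next lemma is the Hirschman interpolation argument of Sutter, Berta and Tomamichel [12]. We include its proof.

**Lemma 3.** *If $F$ is admissible, then $\log\operatorname{tr}e^{-\beta G_F}\le\mathcal E(F)$.*

*Proof.* Let $\omega=e^{-\beta G_F}/\operatorname{tr}e^{-\beta G_F}$ and $\varphi(z)=\operatorname{tr}[F(z)\omega^{1+iz/\beta}]$. This function is bounded and holomorphic. For real $t$, Hölder's inequality gives
$$|\varphi(t)|\le1,\qquad|\varphi(t+i\beta/2)|\le\|F(t+i\beta/2)\|_2.$$
The logarithm of the modulus of a bounded holomorphic function is at most the Poisson integral of its boundary values. On the strip $0<\operatorname{Im}z<\beta/2$ this gives
$$\log|\varphi(iy)|\le\int_{\mathbb R}\frac{\beta^{-1}\sin(2\pi y/\beta)}{\cosh(2\pi t/\beta)+\cos(2\pi y/\beta)}\,\log\|F(t+i\beta/2)\|_2\,dt.$$
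Multiply by $\beta/y$ and let $y\downarrow0$. The right side tends to $\mathcal E(F)$ by dominated convergence. Since
$$\varphi(iy)=1+\frac y\beta\big(S(\omega)-\beta\operatorname{tr}\omega G_F\big)+O(y^2),$$
the left side tends to $S(\omega)-\beta\operatorname{tr}\omega G_F=\log\operatorname{tr}e^{-\beta G_F}$. ∎

We use the following classical result.

**Wiener–Masani factorisation** [13]. *Let $\Phi$ be a measurable Hermitian matrix function on the unit circle with $c\le\Phi\le c'$ almost everywhere, where $0<c\le c'<\infty$. Then there is a matrix function $Q$ on the disc, with $Q$ and $Q^{-1}$ holomorphic and bounded, whose boundary values satisfy $Q^*Q=\Phi$ almost everywhere.*

Here $Q$ is the outer factor of $\Phi$. Its inverse is bounded because $\det Q$ is outer and has boundary modulus bounded below. By conformal mapping, the same statement holds on a strip.

**Proposition 4.** *Let $H$ be any Hermitian operator on $ABC$, with Gibbs state $\rho=e^{-\beta H}/Z$. Let $L$ be admissible on $AB$ and $R$ admissible on $BC$. Then there is a Hermitian $q$ on $B$ such that the state $\omega\propto e^{-\beta(G_R+q)}$ on $BC$ satisfies*
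$$I(A:C|B)_\rho+D(\rho_{BC}\|\omega)\le\mathcal E(LR)-\log Z+\beta\|G_L+G_R-H\|.\tag{2}$$
*Here $\mathcal E(LR)$ is computed on $ABC$.*

*Proof.* **Step 1: the gauge.** On the boundary of the strip $0<\operatorname{Im}z<\beta/2$, define operators on $B$ by
$$\Phi(t)=1,\qquad\Phi(t+i\beta/2)=\operatorname{tr}_A\big[L(t+i\beta/2)^*L(t+i\beta/2)\big].$$
Since $L$ and $L^{-1}$ are bounded, $\Phi$ is bounded above and below by positive constants. Let $Q$ be its Wiener–Masani factor. Then $Q(t)$ is unitary for almost every real $t$.

Extend $Q$ to the lower half of the strip by $Q(z)=(Q(\bar z)^*)^{-1}$. The two bounded holomorphic pieces have the same boundary values almost everywhere on $\mathbb R$. By Morera's theorem they join holomorphically, and by continuity $Q$ is unitary on all of $\mathbb R$.

Replace $Q$ by $Q(0)^{-1}Q$, which leaves $Q^*Q$ unchanged. Now $Q$ is admissible on $B$. Put
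$$q=G_Q,\qquad J=LQ^{-1},\qquad V=QR.$$
Then $J$ is admissible on $AB$, $V$ is admissible on $BC$, and $JV=LR$. Moreover
$$\operatorname{tr}_A[J^*J]=1_B\quad\text{almost everywhere on }\operatorname{Im}z=\beta/2.\tag{3}$$

**Step 2: the factor on $AB$.** The function $F(z)=J(z)\rho_B^{-iz/\beta}$ is admissible on $AB$, with generator $G_J-\beta^{-1}\log\rho_B$. By (3), $\|F(t+i\beta/2)\|_2^2=\operatorname{tr}\rho_B=1$. Lemma 3 therefore gives
$$\log\operatorname{tr}_{AB}\exp(-\beta G_J+\log\rho_B)\le0.$$
The Gibbs variational principle, with trial state $\rho_{AB}$, yields
$$S(\rho_{AB})-S(\rho_B)\le\beta\operatorname{tr}\rho\,G_J.\tag{4}$$

**Step 3: the factor on $BC$.** On $\operatorname{Im}z=\beta/2$, equation (3) gives
$$\|LR\|_2^2=\operatorname{tr}_{ABC}[V^*J^*JV]=\operatorname{tr}_{BC}[V^*V].$$
By Lemma 3, $\log\operatorname{tr}_{BC}e^{-\beta G_V}\le\mathcal E(LR)$. Since $G_V=G_R+q$,
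$$S(\rho_{BC})+D(\rho_{BC}\|\omega)=\beta\operatorname{tr}\rho\,G_V+\log\operatorname{tr}_{BC}e^{-\beta G_V}\le\beta\operatorname{tr}\rho\,G_V+\mathcal E(LR).\tag{5}$$

Add (4) and (5), and subtract $S(\rho)=\beta\operatorname{tr}\rho H+\log Z$. Since $G_J+G_V=G_L+G_R$, we obtain (2). ∎

The bounds on $L^{\pm1}$, $R^{\pm1}$ and $Q^{\pm1}$ were used only qualitatively. They may depend on the system in any way.

As a first example, take $L=e^{izH_A}$ and $R=e^{izH_{BC}}$. Then $\|G_L+G_R-H\|\le|\partial A|$, and $\mathcal E(LR)=\log\operatorname{tr}e^{-\beta(H_A+H_{BC})}\le\log Z+\beta|\partial A|$. With $W=q$ we get
$$I(A:C|B)_\rho+D(\rho_{BC}\|\rho^W)\le2\beta|\partial A|.\tag{6}$$
This is a form of the thermal area law [14]. It will cover small values of $r$.

## 3. Strictly local evolution in a thin strip

Write $\alpha^X_z(b)=e^{izH_X}be^{-izH_X}$ and $\alpha_z=\alpha_z^\Lambda$. Set
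$$a=\frac1{24\kappa},\qquad v=2e\kappa,\qquad\delta_w=\frac{2^w}{\sqrt{w!}}.$$
From now on, the constants $c>0$ and those implicit in $\lesssim$ depend only on $\kappa$ and $\nu$. The value of $c$ may decrease from line to line.

### 3.1 Short complex times

The product in part (b) below is the decomposition of Haah, Hastings, Kothari and Low [15]. We need it at complex times, with a factorially small error. This lemma uses only the case $k=0$ of (G).

**Lemma 5.** *Let $|\operatorname{Im}z|\le a$.*

*(a) If $b$ is supported in a set that meets at most $M$ members of $\Gamma$, then $\|\alpha_z(b)\|\le e^{4aM}\|b\|$.*

*(b) Let $X\subset\Lambda$, let $w\ge1$ be an integer, and let $X'=X[w]$. Put*
$$U(\sigma)=e^{i\sigma H_{X'}}e^{-i\sigma H_{X'\setminus X}}e^{i\sigma H_{X^c}}.$$
*Then $U'=iU(H+E)$, where $E(0)=0$ and*
$$\|\alpha_z(E(\sigma))\|\le|\partial X|\,\delta_w\qquad\text{for }|\sigma|\le a.$$

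*Proof.* Real-time evolution preserves norms, so we may take $z=iy$ with $|y|\le a$.

(a) Expand $\alpha_{iy}(b)$ in nested commutators $[h_{\gamma_k},[\dots,[h_{\gamma_1},b]]]$. Each has norm at most $2^k\|b\|$. It vanishes unless every $\gamma_j$ meets the support of $b$ or an earlier $\gamma_i$. There are at most $\prod_{j=0}^{k-1}(M+\kappa j)$ such sequences. Hence
$$\frac{\|\alpha_{iy}(b)\|}{\|b\|}\le\sum_{k\ge0}\frac{(2a)^k}{k!}\prod_{j=0}^{k-1}(M+\kappa j)=(1-2a\kappa)^{-M/\kappa}\le e^{4aM}.$$

(b) Both $H_{X'}-H_{X'\setminus X}$ and $H-H_{X^c}$ equal the sum of the terms that meet $X$. The terms contained in $X$ commute with $H_{X'\setminus X}$ and $H_{X^c}$. Differentiating $U$ therefore gives
$$E(\sigma)=\sum_{\gamma_0\in\partial X}\alpha^{X^c}_{-\sigma}\big(\alpha_\sigma^{X'\setminus X}-\alpha_\sigma^{X^c}\big)(h_{\gamma_0}).$$
In particular $E(0)=0$.

Fix $\gamma_0$, apply $\alpha_{iy}$ to its summand, and expand all three evolutions. A given commutator $[h_{\gamma_k},[\dots,[h_{\gamma_1},h_{\gamma_0}]]]$ has norm at most $2^k$. Its total coefficient has modulus at most $(3a)^k/k!$. It contributes only if every $\gamma_j$ with $j\ge1$ meets an earlier $\gamma_i$, and some $\gamma_j$ is not contained in $X'$.

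Trace back from that $\gamma_j$ to $\gamma_0\subset X[1]$. Each member of $\Gamma$ has diameter at most one, so the chain has at least $w$ steps. Thus there are indices $0=j_0<j_1<\dots<j_w\le k$ such that $\gamma_{j_n}$ meets $\gamma_{j_{n-1}}$ for each $n$.

Given these indices, choose $\gamma_1,\dots,\gamma_k$ in order. There are at most $\kappa$ choices at each position $j_n$, and at most $\kappa j$ choices at any other position $j$. The number of contributing sequences is therefore at most
$$\sum_{1\le j_1<\dots<j_w\le k}\frac{\kappa^kk!}{j_1\cdots j_w}\le\frac{\kappa^kk!}{w!}\Big(\sum_{j=1}^k\frac1j\Big)^w\le\frac{\kappa^kk!\,(2\sqrt k)^w}{w!}\le\kappa^kk!\,e^{k/2}\delta_w.$$
The last step uses $k^w\le w!\,e^k$. Each $\gamma_0$ thus contributes at most $\delta_w\sum_{k\ge1}(6a\kappa\sqrt e)^k$. This is at most $\delta_w$, because $6a\kappa\sqrt e=\sqrt e/4<1/2$. ∎

### 3.2 All times

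**Lemma 6.** *Assume (G). There is $\ell_0=\ell_0(\kappa,\nu)\ge1$ with the following property. Let $\ell\ge\ell_0$ be an integer, let $\gamma\in\Gamma$, and let $h$ be Hermitian and supported in $\gamma$, with $\|h\|\le1$. Then there is a bounded holomorphic function $h^\ell(z)$ on $|\operatorname{Im}z|<a$, supported in $\gamma[2\ell]$ and Hermitian for real $z$, such that*
$$\|\alpha_{-z}(h^\ell(z))-h\|\lesssim e^{v|\operatorname{Re}z|-c\ell}.\tag{7}$$

*Proof.* **Step 1: real times.** For $u\in\mathbb R$ put $b(u)=\alpha_u^{\gamma[\ell]}(h)$. The Lieb–Robinson bound [16] gives, for every $\gamma'\in\Gamma$,
$$\|[b(u),h_{\gamma'}]\|\le2\sum_{k\ge d(\gamma,\gamma')}\frac{(2\kappa|u|)^k}{k!}\le2e^{v|u|-d(\gamma,\gamma')}.$$
The boundary $\partial(\gamma[\ell])$ has at most $\kappa(1+\ell)^\nu$ members, each at distance at least $\ell$ from $\gamma$. By Duhamel's formula,
$$\|b(u)-\alpha_u(h)\|\lesssim e^{v|u|-\ell/2}\qquad\text{for all }u\in\mathbb R.\tag{8}$$

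**Step 2: complex times of logarithmic length.** Set
$$M=\kappa(1+2\ell)^\nu,\qquad\tau=\log(4(M+\ell)),\qquad\mu=\lceil\tau/a\rceil+1,\qquad w=\lfloor\ell/\mu\rfloor.$$
If $\ell_0$ is large, then $\mu\lesssim\log\ell$ and $w\gtrsim\ell/\log\ell$. Hence $w\log w\gtrsim\ell$, and after enlarging $\ell_0$,
$$\mu M\delta_w\le e^{-c\ell}.\tag{9}$$

Let $X_j=\gamma[\ell+jw]$ for $0\le j\le\mu$. Each $X_j$ lies in $\gamma[2\ell]$, so it meets at most $M$ members of $\Gamma$. Define
$$\mathcal T_\zeta=\alpha^{X_\mu}_{\zeta/\mu}\circ\dots\circ\alpha^{X_1}_{\zeta/\mu}.$$
Let $b$ be supported in $X_0$ with $\|b\|\le1$, and let $|\operatorname{Im}\zeta|\le a$. Then $\mathcal T_\zeta(b)$ is supported in $\gamma[2\ell]$ and has norm at most $e^{2aM}$. We claim that
$$\|\alpha_{-\zeta}\mathcal T_\zeta(b)-b\|\lesssim\begin{cases}e^{-c\ell},&|\operatorname{Re}\zeta|\le\tau,\\ e^{M},&|\operatorname{Re}\zeta|>\tau.\end{cases}\tag{10}$$

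The second case follows from Lemma 5(a), since $6a\le1$.

For the first case put $\sigma=\zeta/\mu$, so that $|\sigma|\le a$. Let $U_j,E_j$ be given by Lemma 5(b) for $X=X_{j-1}$ and $X'=X_j$. On operators supported in $X_{j-1}$, the map $\alpha^{X_j}_\sigma$ is conjugation by $U_j(\sigma)$. Hence
$$\alpha_{-\zeta}\mathcal T_\zeta(b)=YbY^{-1},\qquad Y=e^{-i\zeta H}U_\mu(\sigma)\cdots U_1(\sigma).$$
For $0\le s\le1$ define
$$Y_j(s)=e^{-ij\sigma H}U_j(s\sigma)e^{i(j-s)\sigma H}.$$
Then $Y=Y_\mu(1)\cdots Y_1(1)$, and
$$Y_j(0)=1,\qquad\partial_sY_j=i\sigma Y_j\,\alpha_{(s-j)\sigma}(E_j(s\sigma)).$$
Since $|\operatorname{Im}((s-j)\sigma)|\le a$, Lemma 5(b) bounds the coefficient of this equation by $aM\delta_w$. It follows that $\|Y^{\pm1}-1\|\le e^{a\mu M\delta_w}-1$. Together with (9), this proves (10).

**Step 3: localisation in time.** Let
$$f(\zeta)=e^{-\cosh\zeta}\Big/\int_{\mathbb R}e^{-\cosh s}\,ds.$$
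For real $s$ and $|y|\le a$ we have $|f(s+iy)|\lesssim\exp(-e^{|s|}/4)$. Consequently
$$\int_{\mathbb R} f(s+iy)\,ds=1,\qquad\int_{\mathbb R}|f(s+iy)|e^{v|s|}\,ds\lesssim1,\qquad\int_{|s|>\tau}|f(s+iy)|\,ds\lesssim e^{-M-\ell}.\tag{11}$$
The first identity is a contour shift, and the last bound uses $e^\tau/4=M+\ell$.

Define
$$h^\ell(z)=\int_{\mathbb R}f(z-u)\,\mathcal T_{z-u}(b(u))\,du.$$
This function is bounded and holomorphic on the strip, supported in $\gamma[2\ell]$, and Hermitian for real $z$. By the first identity in (11),
$$\alpha_{-z}(h^\ell(z))-h=\int_{\mathbb R} f(z-u)\,\alpha_{-u}\Big[\big(\alpha_{u-z}\mathcal T_{z-u}(b(u))-b(u)\big)+\big(b(u)-\alpha_u(h)\big)\Big]du.$$
The map $\alpha_{-u}$ is an isometry. By (10) and (11), the first difference contributes $\lesssim e^{-c\ell}+e^Me^{-M-\ell}$. By (8) and (11), the second contributes $\lesssim e^{v|\operatorname{Re}z|-\ell/2}$. This proves (7). ∎

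## 4. Proofs of the theorems

### 4.1 From the thin strip to any temperature

We split $e^{izH}$ into $m$ time slices and cut each slice at a different distance from $A$. Hölder's inequality is used in a similar way to pass from high to low temperature in the tensor-network approximations of [17].

**Lemma 7.** *Let $m\ge\beta/a$ be an integer, and let*
$$A=X_m\subset X_{m-1}\subset\dots\subset X_0\subset A\cup B,\qquad X_j[1]\subset X_{j-1}.$$
*For $1\le j\le m$, let $L_j(z)$ be supported in $X_{j-1}$ and unitary for real $z$, with $L_j(0)=1$. Assume that $L_j^{\pm1}$ are holomorphic and bounded on $|\operatorname{Im}z|<a$. Put*
$$R_j(z)=e^{izH_{X_j^c}},\qquad U_j=L_jR_j,\qquad E_j=-iU_j^{-1}U_j'-H,$$
$$L(z)=L_1(z/m)\cdots L_m(z/m),\qquad R(z)=R_1(z/m)\cdots R_m(z/m).$$
*Then $L(z)R(z)=U_1(z/m)\cdots U_m(z/m)$. There is a Hermitian $W$ supported in $B$ with*
$$I(A:C|B)_\rho+D(\rho_{BC}\|\rho^W)\le\mathcal E(LR)-\log Z+\beta\max_j\|E_j(0)\|.\tag{12}$$
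*Moreover, for every real $t$,*
$$\log\|(LR)(t+i\beta/2)\|_2^2-\log Z\le\beta\max_j\sup_{0\le s\le\beta/(2m)}\|E_j(t/m+is)\|.\tag{13}$$

*Proof.* If $k>j$, then $L_k$ is supported in $X_{k-1}\subset X_j$, so it commutes with $R_j$. This gives the product formula, and hence
$$G_L+G_R=H+\frac1m\sum_jE_j(0).$$
The function $L$ is admissible on $AB$, and $R$ is admissible on $BC$. The operator
$$G_R-H_{BC}=\frac1m\sum_j(H_{X_j^c}-H_{A^c})$$
is supported in $X_1[1]\setminus A\subset B$. Proposition 4 now gives (12), with $W=q+G_R-H_{BC}$.

For (13), fix $j$. Put $y=\beta/(2m)$, $T(s)=U_j(t/m+is)$ and $E(s)=E_j(t/m+is)$. Then $T(0)$ is unitary and $T'=-T(H+E)$. The Dyson series is
$$T(y)=T(0)\sum_{k\ge0}(-1)^k\int_{0<s_1<\dots<s_k<y}e^{-s_1H}E(s_1)e^{-(s_2-s_1)H}\cdots E(s_k)e^{-(y-s_k)H}\,ds.$$
We have $\|e^{-sH}\|_{\beta/s}=Z^{s/\beta}$, and in each term the time increments add up to $y$. Hölder's inequality gives
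$$\|T(y)\|_{2m}\le Z^{1/(2m)}\exp\Big(y\sup_{0\le s\le y}\|E(s)\|\Big).$$
A second application of Hölder's inequality, $\|U_1\cdots U_m\|_2\le\prod_j\|U_j\|_{2m}$, proves (13). ∎

### 4.2 Proof of Theorem 1

Let $m=\lceil\beta/a\rceil$, so that $m\lesssim1+\beta$. Let $\ell$ be the largest integer with $m(2\ell+1)\le r-1$.

If $\ell<\ell_0$, then $r\lesssim1+\beta$, and (1) follows from (6) once $c_1$ is large enough. So assume $\ell\ge\ell_0$. Since $r\le m(2\ell+3)$, we have $\ell\gtrsim r/(1+\beta)$.

**The cuts.** Put $X_j=A[(m-j)(2\ell+1)]$ for $0\le j\le m$. Then $X_0\subset A[r-1]\subset A\cup B$.

For $k\ge1$, each member of $\partial(A[k])$ contains a site at distance exactly $k$ from $A$. The first edge of a shortest path from $A$ to that site lies in some $\gamma'\in\partial A$, so the site lies in $\gamma'[k-1]$. By (G), $|\partial(A[k])|\le\kappa k^\nu|\partial A|$. Therefore
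$$|\partial X_j|\lesssim(1+\beta)^\nu\ell^\nu|\partial A|.\tag{14}$$

**The factors.** Fix $1\le j\le m$. The Hamiltonian $H_{X_j^c}$ satisfies our assumptions with the same $\Gamma$, since it is obtained by setting some terms to zero. Apply Lemma 6 to this Hamiltonian and to each original term $h_\gamma$ with $\gamma\in\partial X_j$. Call the resulting functions $h_{\gamma,j}^\ell$. Define $L_j$ on $|\operatorname{Im}z|<a$ by
$$L_j(0)=1,\qquad L_j'(z)=iL_j(z)\Big(H_{X_j}+\sum_{\gamma\in\partial X_j}h^\ell_{\gamma,j}(z)\Big).$$
The coefficient is bounded, holomorphic, Hermitian on $\mathbb R$, and supported in $X_j[2\ell+1]=X_{j-1}$. So $L_j$ is holomorphic, supported in $X_{j-1}$, and unitary on $\mathbb R$. Integrating vertically from $\mathbb R$ shows that $L_j^{\pm1}$ are bounded. Lemma 7 therefore applies.

**The error.** We have $H=H_{X_j}+H_{X_j^c}+\sum_{\gamma\in\partial X_j}h_\gamma$, and $H_{X_j}$ commutes with $H_{X_j^c}$. Differentiating $U_j=L_jR_j$ gives
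$$E_j(z)=\sum_{\gamma\in\partial X_j}\Big(\alpha_{-z}^{X_j^c}\big(h^\ell_{\gamma,j}(z)\big)-h_\gamma\Big).$$
Use (7) and (14), and absorb $\ell^\nu$ into the exponential. We obtain
$$\|E_j(z)\|\le\eta\,e^{v|\operatorname{Re}z|},\qquad\text{with }\eta\lesssim(1+\beta)^\nu|\partial A|\,e^{-c\ell}.$$

In (13) this error is evaluated at real part $t/m$, and $v/m\le va/\beta<\pi/\beta$. Its growth is therefore slower than the decay of $p$. By (12) and (13),
$$I(A:C|B)_\rho+D(\rho_{BC}\|\rho^W)\le\beta\eta\Big(1+\int_{\mathbb R}p(t)e^{\pi|t|/\beta}\,dt\Big)\le5\beta\eta.$$
Since $\ell\gtrsim r/(1+\beta)$, this is (1). ∎

### 4.3 Proof of Theorem 2

Put $x=\sqrt{r/(1+\beta)}$. By (6) we may assume $x\ge1/a$. Let
$$m=\lceil(1+\beta)x\rceil,\qquad w=\lfloor(r-1)/m\rfloor.$$
Then $m\ge\beta/a$ and $w\ge x/4$. Apply Lemma 7 with
$$X_j=A[(m-j)w],\qquad L_j(z)=e^{izH_{X_{j-1}}}e^{-izH_{X_{j-1}\setminus X_j}}.$$
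Now $U_j$ is the product in Lemma 5(b), so $E_j(0)=0$.

For $|t|\le am/2$ and $0\le s\le\beta/(2m)$ we have $|t/m+is|\le a$. For these $t$, Lemma 5(b) bounds the right side of (13) by $\beta|\Gamma|\delta_w$.

For arbitrary $t$, with $y=\beta/(2m)$,
$$\|U_j(t/m+iy)\|_{2m}\le\|U_j(t/m+iy)e^{yH}\|\,\|e^{-yH}\|_{2m}\le e^{4y|\Gamma|}Z^{1/(2m)}.$$
So the left side of (13) is always at most $4\beta|\Gamma|$.

Finally, $\int_{|t|>am/2}p(t)\,dt\le2e^{-\pi am/\beta}\le2e^{-\pi ax}$. By (12),
$$I(A:C|B)_\rho+D(\rho_{BC}\|\rho^W)\le\beta|\Gamma|\big(\delta_w+8e^{-\pi ax}\big).$$
Since $\delta_w=O(e^{-w})$ and $w\ge x/4$, the theorem follows. ∎
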